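\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LE}{\mathsf{LE}}
\newcommand{\A}{\mathcal A}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tI}{t_{\mathrm I}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{\textsc{Only an infinite clique minor can separate the Liouville property from the intersection property}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a connected countable graph has no infinite clique minor if and only if every Liouville random walk on it has the intersection property. If such a walk is transient, then even the loop-erasures of two independent trajectories meet infinitely often. This settles, in optimal form, the question of Benjamini, Curien and Georgakopoulos on excluded minors. We also prove a quantitative version for finite graphs, and answer their question on sphere packings of $\R^3$ in the negative.
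\end{abstract}

\section{Introduction}

Throughout, $G=(V,E)$ is a connected countable graph, whose degrees may be infinite. A \emph{random walk on $G$} is any Markov chain on $V$ which at each step stays put or crosses an edge; it need not be reversible or irreducible. It is a \emph{network walk} if it chooses edges proportionally to positive conductances whose sum around each vertex is finite. Simple random walk on a multigraph is an example. A walk is \emph{Liouville} if all its bounded harmonic functions are constant, and it has the \emph{intersection property} if two independent trajectories almost surely share a vertex, wherever they start. It is \emph{transient} if, from any starting point, it a.s.\ visits each vertex finitely often. Finally, for $r\leq\infty$, we say that $G$ has a \emph{$K_r$ minor} if it contains $r$ disjoint connected sets of vertices, any two of which are joined by an edge. Our main result is:

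\begin{theorem}\label{main}
The following are equivalent.
\begin{itemize}
\item[\rm(a)] $G$ has no $K_\infty$ minor.
\item[\rm(b)] Every Liouville random walk on $G$ has the intersection property.
\item[\rm(c)] Every Liouville network walk on $G$ has the intersection property.
\item[\rm(d)] For every transient Liouville random walk on $G$ and any two starting points, the loop-erasures of two independent trajectories a.s.\ share infinitely many vertices.
\end{itemize}
\end{theorem}

It is classical that the intersection property implies the Liouville property. Benjamini, Curien and Georgakopoulos \cite{BCG} proved the converse for planar graphs. They asked for which other families it holds, and suggested that excluding any finite minor should suffice. Theorem~\ref{main} confirms this and identifies the exact hypothesis, which allows $G$ to contain every finite graph as a minor.

Conclusion (d) goes beyond \cite{BCG} already for planar graphs. Lyons, Peres and Schramm \cite{LPS} showed that an infinite intersection always survives the loop-erasure of one trajectory, and asked whether it survives the loop-erasure of both \cite[Question 6.3]{LPS}. Positive answers are known for $\Z^4$ \cite{Lawler} and $\Z^3$ \cite{Cai}. Theorem~\ref{main} gives one for all walks on graphs with no $K_\infty$ minor.

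On these graphs we can also say exactly when two trajectories meet infinitely often, without assuming the Liouville property.

\begin{corollary}\label{atoms}
Let $X,Y$ be independent trajectories of a transient random walk on a graph with no $K_\infty$ minor. Up to null sets, the following events coincide: $X$ and $Y$ have infinite intersection; their loop-erasures have infinite intersection; $X$ and $Y$ end in the same atom of the Poisson boundary.
\end{corollary}

On a finite graph the two properties become two time scales. One is the total variation mixing time $\tmix=\tmix(1/4)$. The other is the \emph{intersection time} $\tI$, the maximum over the starting points of the expectation of the first $t$ such that $\{X_0,\dots,X_t\}$ meets $\{Y_0,\dots,Y_t\}$. Peres, Sauerwald, Sousi and Stauffer \cite[Corollary 1.2]{PSSS} proved that $\tmix\leq C\,\tI$ for all lazy irreducible reversible chains, and that the two times are comparable on trees. Here and below, $c$ and $C$ are positive absolute constants which may change from line to line.

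\begin{theorem}\label{finite}
For every lazy irreducible reversible random walk on a finite graph with no $K_r$ minor, $r\geq3$, we have $\tI\leq C\,r\,\tmix$.
\end{theorem}

In particular $\tI$ and $\tmix$ agree up to absolute constants on all planar networks. The factor $r$ is optimal up to a logarithm, see Section~\ref{remarks}.

It was also asked in \cite{BCG} whether planarity can be replaced by sphere-packability in $\R^3$. It cannot, even for congruent spheres.

\begin{theorem}\label{Z3}
There is a connected induced subgraph of $\Z^3$, of maximum degree $3$, on which simple random walk is Liouville but does not have the intersection property. It is the tangency graph of the balls of radius $1/2$ centred at its vertices.
\end{theorem}

\section{Proofs}

The main idea is as follows. Suppose that $n$ independent trajectories of a Liouville walk have finite pairwise intersections. Arbitrarily far from the origin, some two of them can be joined by a path avoiding all the others. A zero-one law and symmetry then force \emph{every} two of them to be joined in this way, and this builds a clique minor. Combining a zero-one law with the symmetry between independent walks is an idea of \cite{BCG}, where three walks cut the plane into three regions. We replace the regions by the ray graph of infinite graph theory, see Bowler et al.\ \cite{Bowler}.

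A \emph{path} is a sequence of vertices, each equal or adjacent to the previous one. We use the same symbol for a path and its set of vertices, and write $P_x$ for the law of the walk $X$ started at $x$. An event $I$ concerning an infinite path is \emph{invariant} if deleting the first term of the path does not affect it. In that case $x\mapsto P_x(I)$ is harmonic and, by L\'evy's zero-one law,
\begin{equation}\label{levy}
P_{X_n}(I)\longrightarrow \mathbf 1_I(X)\qquad\text{a.s.}
\end{equation}
Conversely, a bounded harmonic function satisfies $h(x)=E_x[\limsup h(X_n)]$. This gives the usual criterion: a walk is Liouville if and only if each invariant event has probability $0$ from all starting points or probability $1$ from all starting points. Note also that if a transient walk has the intersection property, then $X\cap Y$ is a.s.\ infinite, because the parts of $X$ and $Y$ after any given time still meet.

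\subsection{Building a clique minor}

A \emph{tail event} is a Borel family of subsets of $V$ which is unaffected by adding or removing finitely many vertices.

\begin{proposition}\label{key}
Let $\gamma$ be a random infinite path in a countable graph which a.s.\ visits each vertex finitely often, and for which every tail event has probability $0$ or $1$. If the graph has no $K_\infty$ minor, then two independent copies of $\gamma$ a.s.\ have infinite intersection.
\end{proposition}

\begin{proof}
Let $\gamma_1,\gamma_2,\dots$ be independent copies of $\gamma$. We first observe that an event concerning the sets $\gamma_1,\dots,\gamma_n$ which is unaffected by finite changes to each of them has probability $0$ or $1$. Indeed, for fixed $\gamma_1,\dots,\gamma_{n-1}$ it is a tail event for $\gamma_n$, and so has probability $0$ or $1$. Which of the two values occurs is unaffected by finite changes to $\gamma_1,\dots,\gamma_{n-1}$, and we conclude by induction and Fubini's theorem. Thus, if the conclusion fails, all the sets $\gamma_i\cap\gamma_j$ with $i\neq j$ are a.s.\ finite. We assume this and construct a $K_\infty$ minor.

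Let $S$ be a finite set of vertices. Exactly one component of the complement of $S$ contains all but finitely many vertices of $\gamma$. For each of the countably many components, this is a tail event. Hence the component is a.s.\ equal to a deterministic one, which we call $D_S$. Almost surely every $\gamma_i$ meets every $D_S$.

For distinct $i,j\leq n$ consider the event
\[
L^n_{ij}=\Big\{\text{for every finite $S$, some path joins $\gamma_i$ to $\gamma_j$ and avoids } S\cup\!\!\bigcup_{k\leq n,\ k\neq i,j}\!\!\gamma_k\Big\}.
\]
It is unaffected by finite changes, since the modified vertices can be added to $S$. So its probability is $0$ or $1$, and by symmetry it does not depend on the pair $i,j$.

We claim that a.s.\ $L^n_{ij}$ holds for some pair. Let $S_1\subset S_2\subset\cdots$ be finite sets exhausting the graph, with $S_1$ containing all pairwise intersections of $\gamma_1,\dots,\gamma_n$. Among the paths in $D_{S_m}$ joining two different sets among $\gamma_1,\dots,\gamma_n$, take a shortest one. These sets are disjoint inside $D_{S_m}$, so by minimality the path meets no third one. Some pair $i,j$ arises for infinitely many $m$, and for this pair $L^n_{ij}$ holds. This proves the claim. It follows that almost surely \emph{all} the events $L^n_{ij}$ hold.

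Fix such an outcome. We construct disjoint, connected, pairwise adjacent sets $B_1,B_2,\dots$, where $B_i$ differs from $\gamma_i$ in finitely many vertices. Put $B_1=\gamma_1$, and suppose that $B_1,\dots,B_{n-1}$ are given. The path $\gamma_n$ visits their union finitely often, so we may start with $B_n$ equal to a final segment of $\gamma_n$ which avoids them. Now treat $i=1,\dots,n-1$ in turn. Since $L^n_{in}$ is unaffected by finite changes, some path from the current $B_n$ to $B_i$ avoids the other $B_k$. Add to $B_n$ the part of this path preceding its first visit to $B_i$. This keeps $B_n$ connected and disjoint from the earlier sets, and makes it adjacent to $B_i$. The earlier sets are not modified, so the sets $B_1,B_2,\dots$ form a $K_\infty$ minor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, {\rm(a)}$\Rightarrow${\rm(b)}]
Consider a Liouville walk. If it is not transient, then some vertex is visited infinitely often with positive probability from some starting point. This event is invariant, so all trajectories a.s.\ visit that vertex. If the walk is transient, Proposition~\ref{key} applies to $X$, because a tail event for the vertex set of $X$ is invariant. So $X\cap Y$ is a.s.\ infinite when $X$ and $Y$ start at the same point. For fixed $X$ this is an invariant event for $Y$, so the starting point of $Y$ is irrelevant.
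\end{proof}

\subsection{Erasing the loops}

The \emph{loop-erasure} $\LE(X)=(\ell_0,\ell_1,\dots)$ of a transient trajectory is defined by $\ell_0=X_0$ and $\ell_{j+1}=X_{s_j+1}$, where $s_j$ is the time of the last visit to $\ell_j$. The same definition applies to finite paths. It is not clear that tail events for $\LE(X)$ are invariant events for $X$, so a separate zero-one law is needed. We use two known results.

\begin{itemize}
\item \cite[Theorem 1.1]{LPS} Let $X,Y$ be independent trajectories of a transient Markov chain, with arbitrary starting points. Almost surely, if $X\cap Y$ is infinite then so is $\LE(X)\cap Y$.
\item \cite{Wilson} Take a finite Markov chain with a root which can be reached from every state. Starting from the root alone, go through the states in some order, each time adding the loop-erasure of an independent trajectory run from that state until it hits the current tree. The law of the final tree does not depend on the order.
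\end{itemize}

\begin{lemma}\label{lerw}
Consider a transient Markov chain with the intersection property, and a tail event $\A$. Then $P_x(\LE(X)\in\A)$ does not depend on $x$, and equals $0$ or $1$.
\end{lemma}

\begin{proof}
Let $X,Y$ be independent and start at $x,y$. By the first result above, $Y$ hits $\LE(X)$ at an a.s.\ finite first time $\tau$. Let $Z$ be the path which follows $\LE(Y[0,\tau])$ and then continues along $\LE(X)$. We check that $Z$ has the law of $\LE(Y)$, by the approximation used for networks in \cite{BLPS}.

For a finite set $W\ni x,y$, identify the complement of $W$ to a root and stop the trajectories there. Call them $X^W,Y^W$, and build $Z^W$ from them as above. Wilson's theorem, for orders beginning with $x,y$ and with $y,x$, shows that $Z^W$ has the law of $\LE(Y^W)$. Once $W$ contains $X[0,s_j]$, the path $\LE(X^W)$ begins with $\ell_0,\dots,\ell_j$, and its other vertices, apart from the root, lie in $X(s_j,\infty)$. For large $j$ we have $Y_\tau\in\{\ell_0,\dots,\ell_j\}$, and $X(s_j,\infty)$ avoids $Y[0,\tau]$. Hence, as $W$ exhausts the state space, $Z^W$ converges to $Z$ term by term. Likewise $\LE(Y^W)$ converges to $\LE(Y)$. So $Z$ has the law of $\LE(Y)$. Since $Z$ and $\LE(X)$ differ in finitely many vertices, the number $u=P_x(\LE(X)\in\A)$ does not depend on $x$.

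Next let $K$ be finite and put $f(y)=P_y(X\cap K=\varnothing)$. The chain conditioned to avoid $K$ is a Markov chain on $\{f>0\}$. By absolute continuity it is transient and has the intersection property. The first part of the proof therefore shows that
\[
u_K=P_y\big(\LE(X)\in\A\ \big|\ X\cap K=\varnothing\big)
\]
does not depend on $y\in\{f>0\}$. We have $|u_K-u|\leq1-f(y)$ for all such $y$, and $\sup f=1$ because $E_x[f(X_n)]\to1$ by transience. Thus $u_K=u$.

Finally, let $\eta=(\eta_0,\dots,\eta_n)$ be a possible beginning of $\LE(X)$, with $n\geq 1$, and let $K=\{\eta_0,\dots,\eta_{n-1}\}$. The event that $\LE(X)$ begins with $\eta$ and that $s_{n-1}=s$ is
\[
\big\{\LE(X[0,s])=(\eta_0,\dots,\eta_{n-1}),\ X_{s+1}=\eta_n\big\}\cap\big\{X[s+1,\infty)\cap K=\varnothing\big\},
\]
and on it $(\ell_n,\ell_{n+1},\dots)=\LE(X[s+1,\infty))$. By the Markov property at time $s+1$, the conditional probability of $\{\LE(X)\in\A\}$ given this event is $u_K=u$. Summing over $s$, we see that $\{\LE(X)\in\A\}$ is independent of $(\ell_0,\dots,\ell_n)$ for every $n$. It is therefore independent of itself.
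\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, {\rm(a)}$\Rightarrow${\rm(d)}]
We already know that the walk has the intersection property. By Lemma~\ref{lerw}, Proposition~\ref{key} applies to $\LE(X)$, which gives (d) for equal starting points. For fixed $X$, having infinite intersection with $\LE(X)$ is a tail event for $\LE(Y)$. By Lemma~\ref{lerw} its probability does not depend on the starting point of $Y$.
\end{proof}

Neither implication used the connectedness of $G$.

\begin{proof}[Proof of Corollary~\ref{atoms}]
Let $P=\sum_xw_xP_x$, with positive weights summing to $1$. The atoms of the Poisson boundary are the atoms of the invariant $\sigma$-field under $P$, and there are at most countably many. Conditioned on an atom $I$, the walk is a transient random walk on the subgraph induced by $\{x:P_x(I)>0\}$. It is Liouville, since for every invariant $J$ one of $I\cap J$ and $I\setminus J$ is null. By (d), the third event in the corollary a.s.\ implies the second, which implies the first.

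Now let $X,Y$ start at $x,y$ and let $I$ be any invariant event. By \eqref{levy}, we have $\mathbf 1_I(X)=\mathbf 1_I(Y)$ a.s.\ on the event that $X\cap Y$ is infinite. So on this event, if one trajectory lies in an atom then the other lies in the same atom. For any $\varepsilon>0$, the complement of the atoms splits into finitely many invariant events of $P$-measure at most $\varepsilon$. The probability that $X$ and $Y$ lie in the same one of these is at most $\varepsilon/w_y$. Letting $\varepsilon\to0$ shows that the first event a.s.\ implies the third.
\end{proof}

\subsection{An example in $\Z^3$, and the converse}

We construct a subgraph $Q$ of $\Z^3$. The \emph{level} of a point $(x,y,z)$ is $t=x+y+z$. The vertices of $Q$ on level $t\geq0$ will be those with $(x,y)\in U_t\times W_t$, where $U_0=W_0=\{0\}$. Between two consecutive levels, one of the coordinates $x,y$ is \emph{active} and the other is \emph{frozen}. Along an edge to the next level the frozen coordinate is unchanged, and the active one increases by $0$ or $1$ according to a rule which ignores the frozen one. Every such edge is an edge of $\Z^3$.

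The rules are grouped into two kinds of \emph{moves} of order $a\geq0$. We describe them up to translation, writing $\ell=2^a$. Each lasts $2\ell+1$ steps.
\begin{itemize}
\item \emph{Split.} The active coordinate initially ranges over $\{0,\dots,\ell-1\}$. For $\ell$ steps the value $i$ follows the track $s\mapsto i+\min(i,s)$, which ends at $2i$. In the next step $2i$ is joined to both $2i$ and $2i+1$. For the last $\ell$ steps the values do not change.
\item \emph{Merge.} The active coordinate initially ranges over $\{0,\dots,2\ell-1\}$. For $\ell$ steps the values do not change. In the next step both $2i$ and $2i+1$ are joined to $2i+1$. For the last $\ell$ steps this value follows the track $s\mapsto\min(2i+1+s,\ \ell+i)$, which ends at $\ell+i$.
\end{itemize}
The tracks are disjoint, since their formulas are strictly increasing in $i$. A split turns an interval of $\ell$ values into an interval of $2\ell$ values, and a merge does the reverse.

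The graph $Q$ is built in rounds $k=0,1,2,\dots$ At the beginning of round $k$ each coordinate ranges over an interval of $2^k$ values. We apply to $x$ the merges of orders $k-1,\dots,0$, followed by the splits of orders $0,\dots,k$. Then we do the same to $y$. Thus each coordinate in turn is forgotten, while the other keeps the graph wide.

Round $k$ has $4k+2$ moves. A move of order $a$ in it consists of $2^{a+k}$ or $2^{a+k+1}$ disjoint tripods, all of whose legs have length at least $2^a$. The tripods of consecutive moves are glued leaf to leaf. So $Q$ is connected and has maximum degree $3$, and its vertices of degree $3$ are the centres of the tripods.

By a \emph{subdivision} of $Q$ we mean a network obtained by replacing each edge by a path of some finite length $n\geq 1$, depending on the edge, whose edges get conductance $n$.

\begin{lemma}\label{Q}
The network walk on any subdivision $Q'$ of $Q$ is transient and Liouville, and two independent trajectories a.s.\ have finite intersection.
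\end{lemma}

\begin{proof}
Consider first simple random walk on $Q$. Let $e_t$ be the number of edges between levels $t$ and $t+1$. All vertices of a level have the same number of neighbours above, and the same number below. So the level of the walk is the network walk on $\{0,1,\dots\}$ with conductances $e_t$. A move of order $a$ in round $k$ contributes at most $(2^{a+1}+1)2^{-a-k}\leq3\cdot2^{-k}$ to $\sum 1/e_t$. Hence, for $t$ in round $k$,
\[
\rho_t:=\sum_{s\geq t}\frac1{e_s}\leq C(k+1)2^{-k}.
\]
In particular the walk is transient.

Two walks started on the same level can be coupled so that their levels always agree, and so that once their $x$-coordinates agree they do so forever, and likewise for $y$. This is possible because, given the level and the direction of a step, the options for one coordinate do not depend on the other. Every round contains a level with $|U_t|=1$ and a level with $|W_t|=1$, so the two walks a.s.\ coalesce. A bounded harmonic function is therefore a function $h(t)$ of the level. Harmonicity gives $h(1)=h(0)$, and then inductively $h(t+1)=h(t)$. So $Q$ is Liouville.

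Let $o$ be the origin, and let $g(v,w)$ be the expected number of visits to $w$ from $v$, divided by the degree of $w$. Let $v$ be the centre of a tripod of order $a$ in round $k$, and let $t$ be its level. Reversibility and the level process give $g(o,v)=g(v,o)=\rho_t$. Also $g(v,v)$ is the effective resistance from $v$ to infinity, which is at least $2^a/3$ because of the three legs. So the probability of hitting $v$ from $o$ is
\[
q(v)=\frac{g(o,v)}{g(v,v)}\leq C(k+1)2^{-k-a}.
\]
Summing over all centres, we get
\begin{equation}\label{sum}
\sum_vq(v)^2\leq C\sum_{k\geq0}(4k+2)(k+1)^22^{-k}<\infty .
\end{equation}

Now pass to $Q'$. A harmonic function on $Q'$ is affine along the subdivided edges and restricts to a harmonic function on $Q$, so $Q'$ is Liouville. The walk on $Q'$, observed at successive distinct vertices of $Q$, is simple random walk on $Q$. It is thus transient and has the same hitting probabilities $q(v)$. Cutting $Q'$ at the centres divides it into finite paths. One of them contains $o$. Each of the others has two centres $v,w$ as its ends, and is visited from $o$ with probability at most $q(v)+q(w)$. The expected number of these paths visited by both of two independent walks from $o$ is therefore at most $1+6\sum_v q(v)^2$, which is finite by \eqref{sum}. So the intersection is a.s.\ finite, and by irreducibility this holds for all starting points.
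\end{proof}

\begin{proof}[Proof of Theorem~\ref{Z3}]
Take the points $2v$, for $v$ a vertex of $Q$, and $v+w$, for $vw$ an edge of $Q$. By parity, two points of the same type are not adjacent in $\Z^3$, and the only neighbours of $v+w$ with even coordinates are $2v$ and $2w$. So these points induce the graph obtained from $Q$ by subdividing each edge once, and Lemma~\ref{Q} applies.
\end{proof}

To move this example into an arbitrary graph with a $K_\infty$ minor, we use a simple comparison.

\begin{lemma}\label{compare}
Let $p$ and $p'$ be transition matrices on $V$ and on $V'\subset V$, with $p(u,v)\leq p'(u,v)$ whenever $p'(u,v)>0$. Suppose that, from any starting point, the $p$-chain a.s.\ makes only finitely many steps which are impossible for $p'$. Consider an event concerning finitely many independent trajectories, invariant in each of them. If it is null for $p'$ from all starting points, then it is null for $p$ from all starting points.
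\end{lemma}

\begin{proof}
On the set of paths all of whose steps are possible for $p'$, the law of the $p$-chain is bounded by that of the $p'$-chain with the same starting point. By the Markov property and invariance, there is probability zero that the event holds and that all steps after time $n$ are possible for $p'$. Let $n\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Clearly (b) implies (c). Suppose that $G$ has a $K_\infty$ minor. We show that (b), (c) and (d) all fail.

Assign distinct sets of the minor to the vertices of $Q$. For each edge of $Q$ choose an edge of $G$ between the two corresponding sets, and in each set take a minimal tree containing the endpoints of the chosen edges. Since $Q$ has maximum degree $3$, this gives a subgraph of $G$ which, with the appropriate conductances, is a subdivision $Q'$ of $Q$. Give the remaining edges of $G$ positive conductances with finite total sum.

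The resulting network on $G$ contains $Q'$, so it is transient by Rayleigh's monotonicity principle. Let $g(x,u)$ be the expected number of visits to $u$ from $x$, divided by the total conductance at $u$. Then $g(x,u)=g(u,x)\leq g(x,x)$. The expected number of crossings of an edge by the walk from $x$ is thus at most $2g(x,x)$ times its conductance. Hence the walk a.s.\ makes only finitely many steps along edges outside $Q'$, and Lemma~\ref{compare} applies with $p'$ the walk on $Q'$.

By Lemma~\ref{Q}, each invariant event or its complement is null for $p'$ from all starting points, and so is the event that two trajectories have infinite intersection. The same is then true on $G$. We have found a transient Liouville network walk on $G$ whose trajectories a.s.\ have finite intersection.
\end{proof}

\subsection{Finite graphs}

The finite substitute for Proposition~\ref{key} is the next lemma. It is a variant of the crossing inequalities for flows of Biswal, Lee and Rao \cite{BLR} and of Kelner, Lee, Price and Teng \cite{KLPT}, and the random construction of a minor in its proof follows their method. See \cite{KS} for related congestion bounds with a quadratic dependence on $r$.

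\begin{lemma}\label{cross}
Let $G$ have no $K_r$ minor, $3\leq r<\infty$, and let $\pi$ be a probability measure on $V$. Let $\mu$ be a measure on finite paths, of total mass at least $3/4$, which for all $a,b$ gives mass at most $\pi(a)\pi(b)$ to the paths from $a$ to $b$. Then
\[
q:=(\mu\otimes\mu)\{(\gamma,\gamma'):\gamma\cap\gamma'\neq\varnothing\}\geq c\,r^{-2}.
\]
\end{lemma}

\begin{proof}
We first find a graph $F$ with $m\leq Cr^2$ edges such that every subgraph $F'$ with at least $m/4$ edges has a $K_r$ minor. We use a theorem of Krivelevich and Nenadov \cite[Theorem 1.2]{KN}: for each $\varepsilon>0$ there is $\beta>0$ such that a graph on $n\geq n_0(\varepsilon)$ vertices, with degrees at most $d$ (where $d\geq3$), in which every set $S$ of at most $n/2$ vertices has at least $\varepsilon d|S|$ boundary edges, has a clique minor of order at least $\beta\sqrt n$.

Fix a large $d$. For all large even $N$ there is a $d$-regular graph $F$ on $N$ vertices whose nontrivial eigenvalues are at most $d/16$ in absolute value \cite{Friedman}. By the expander mixing lemma, a set $U$ of at most $N/16$ vertices spans at most $d|U|/16$ edges. Let $F'$ be a spanning subgraph with at least $m/4=dN/8$ edges. Start with the trivial partition of the vertices. Whenever a part $U$ with $|U|>N/16$ has a subset $S$ with $|S|\leq|U|/2$ which sends fewer than $d|S|/100$ edges of $F'$ to $U\setminus S$, split it into $S$ and $U\setminus S$. Each vertex belongs to $S$ at most four times, so in the end at most $dN/25$ edges of $F'$ join different parts. As $\frac1{16}+\frac1{25}<\frac18$, some final part has more than $N/16$ vertices. The quoted theorem applies to this part with $\varepsilon=1/100$, so we may take $N\leq Cr^2$.

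Now choose independent $\pi$-distributed points $a_i$ and $b_e$, for all vertices $i$ and edges $e$ of $F$. Given these, and independently for each incident pair $(i,e)$, let $\gamma_{i,e}$ be equal to a given path $\gamma$ from $a_i$ to $b_e$ with probability $\mu(\gamma)/(\pi(a_i)\pi(b_e))$. With the remaining probability it is undefined. Unconditionally, $\gamma_{i,e}=\gamma$ with probability $\mu(\gamma)$. Call $\gamma_{i,e}$ and $\gamma_{j,f}$ \emph{unrelated} if $i\neq j$ and $e\neq f$; they are then independent. An edge $e=ij$ is \emph{good} if $\gamma_{i,e}$ and $\gamma_{j,e}$ are defined and neither meets a path unrelated to it. This has probability at least $\frac12-4mq$.

Suppose that $q\leq1/(16m)$. Then in some outcome at least $m/4$ edges are good, so the good edges form a graph $F'$ with a $K_r$ minor. Since $r\geq3$, we may repeatedly delete vertices of degree at most one, and assume that $F'$ has minimum degree at least two. Order its vertices, and let $e=ij$ be an edge of $F'$ with $i<j$. The point $a_i$ is not on $\gamma_{j,e}$, because it lies on $\gamma_{i,f}$ for another good edge $f$. On the other hand $\gamma_{i,e}$ ends on $\gamma_{j,e}$. Shorten $\gamma_{i,e}$ by stopping it just before it first hits $\gamma_{j,e}$. Having done this for every edge, let $B_i$ be the union of the $\gamma_{i,e}$ over the edges $e$ of $F'$ at $i$. These sets are connected and disjoint, and $B_i$ is adjacent to $B_j$ whenever $ij$ is an edge of $F'$. So $G$ has a $K_r$ minor, a contradiction. Hence $q>1/(16m)$.
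\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
Let $p$ be the transition matrix and $\pi$ its stationary law, and put $t=\tmix$ and $T=2t$. Reversibility and the Cauchy--Schwarz inequality give the standard bound
\begin{equation}\label{sep}
\frac{p^T(x,y)}{\pi(y)}=\sum_z\frac{p^t(x,z)p^t(y,z)}{\pi(z)}\geq\Big(\sum_z\min\big(p^t(x,z),p^t(y,z)\big)\Big)^2\geq\frac14 .
\end{equation}
Let $\nu$ be the law of the path obtained by choosing $a,b$ independently from $\pi$, and running the walk from $a$ for $T$ steps, conditioned to end at $b$. Choose an integer $n\leq Cr$ such that the lower bound in Lemma~\ref{cross} is at least $n^{-2}$.

We claim that if $\gamma_1,\dots,\gamma_n,\gamma'_1,\dots,\gamma'_n$ are independent with law $\nu$, then some $\gamma_i$ meets some $\gamma'_j$ with probability at least $1/8$. Call a path \emph{light} if the paths meeting it have $\nu$-measure at most $1/n$. If the light paths have measure less than $3/4$, then already $\gamma_1$ meets some $\gamma_j'$ with probability at least $\frac14(1-e^{-1})\geq\frac18$. Otherwise apply Lemma~\ref{cross} to the restriction $\mu$ of $\nu$ to the light paths. Let $M$ count the pairs $(i,j)$ for which $\gamma_i$ and $\gamma'_j$ are light and meet, so that $E[M]=n^2q\geq1$. Sorting the terms of $M^2$ according to whether they share zero, one or two indices, we obtain
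\[
E[M^2]\leq E[M]^2+2n^3\,\frac qn+E[M]=E[M]^2+3E[M].
\]
Thus $P(M>0)\geq E[M]^2/E[M^2]\geq1/4$, and the claim follows.

Consider the blocks $X[(2i-1)T,2iT]$, $i\geq1$. By two applications of \eqref{sep}, given $X[0,(2i-2)T]$, the $i$th block equals $\gamma$ with probability at least $\nu(\gamma)/16$. Using additional randomness, we can therefore mark some blocks so that, whatever the past, the $i$th block is marked and equal to $\gamma$ with probability exactly $\nu(\gamma)/16$. The marks are then independent, and given the marks, the marked blocks are independent with law $\nu$. By Chebyshev's inequality, at least $n$ of the first $64n$ blocks are marked with probability at least $1/2$. The same holds independently for $Y$. By the claim, from any starting points the trajectories meet by time $128nT$ with probability at least $1/32$. Iterating gives $\tI\leq 32\cdot128\,nT\leq Cr\,\tmix$.
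\end{proof}

\section{Concluding Remarks}\label{remarks}

\paragraph{Three walks.} Theorem~\ref{main} has no analogue for three trajectories, even for simple random walk on a planar multigraph. We build an example level by level, each level being a cyclic group. Stage $k\geq1$ starts from $\Z/N\Z$ with $N=2^{k^2}$. It has $N^2$ steps in which $i$ is joined to $i$ and $i+1$ on the next level. These are followed by $2k+1$ steps in which the size of the level doubles and $i$ is joined to $2i$ and $2i+1$. This graph embeds in a cylinder, so it is planar. Give the edges between levels $t$ and $t+1$ multiplicity $4^{t^2}$. From level $t$ the walk steps down with probability at most $4^{1-2t}$, so a.s.\ it eventually only steps up. By Lemma~\ref{compare} it is enough to study the chain which always moves to a uniformly chosen upper neighbour.

In the first part of a stage, the difference of two such chains is a lazy simple random walk on $\Z/N\Z$. It hits $0$ in expected time at most $N^2/2$, hence within $N^2$ steps with probability at least $1/2$. So two trajectories a.s.\ meet infinitely often, and the graph is Liouville.

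Now start three chains independently and uniformly on level $0$, so that they are uniform on every level. If the first part of stage $k$ were prolonged to $2N^2$ steps, it would contain on average at most $3$ triple meetings. Three chains at the same point are together again $s$ steps later with probability at least $c/s$. So a first triple meeting within $N^2$ steps would be followed on average by at least $c\log N$ more. Its probability is therefore at most $C/\log N\leq C/k^2$. Doubling steps keep distinct points distinct, so by the Borel--Cantelli lemma the triple intersection is a.s.\ finite. Every vertex can be reached from level $0$, so this holds for all starting points.

\paragraph{Spanning forests.} On a transient locally finite network with no $K_\infty$ minor, the number of trees of the wired uniform spanning forest a.s.\ equals the dimension, finite or infinite, of the space of bounded harmonic functions. In particular this forest is connected exactly when the network is Liouville. Indeed, by \cite[Theorem 9.4]{BLPS} the number of trees is the supremum of those $k$ for which $k$ independent trajectories, from suitable starting points, are pairwise disjoint with positive probability. If the dimension is at least $k$, there are $k$ disjoint invariant events of positive probability. Trajectories lying in different ones are eventually disjoint by \eqref{levy}, so there are at least $k$ trees. If the dimension is less than $k$, the Poisson boundary consists of fewer than $k$ atoms, and by Corollary~\ref{atoms} two of any $k$ trajectories meet.

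\paragraph{The dependence on $r$.} A cubic expander on $N$ vertices has no $K_r$ minor once $r(r-1)>3N$. Its lazy walk has $\tmix=O(\log N)$. It also has $\tI\geq c\sqrt N$, because two stationary trajectories meet by time $t$ with probability at most $(t+1)^2/N$. So the factor $r$ in Theorem~\ref{finite} cannot be replaced by anything of smaller order than $r/\log r$. We do not know whether $r/\log r$ is the correct order.

\begin{thebibliography}{99}

\bibitem{BCG} I.~Benjamini, N.~Curien and A.~Georgakopoulos. The Liouville and the intersection properties are equivalent for planar graphs. \emph{Electron. Commun. Probab.} 17 (2012), no.~42, 1--5.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001), 1--65.

\bibitem{BLR} P.~Biswal, J.~R.~Lee and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM} 57 (2010). arXiv:0808.0148.

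\bibitem{Bowler} N.~Bowler, C.~Elbracht, J.~Erde, J.~P.~Gollin, K.~Heuer, M.~Pitz and M.~Teegen. Ubiquity in graphs II: Ubiquity of graphs with nowhere-linear end structure. arXiv:1809.00602.

\bibitem{Cai} G.~Cai. A quadratic ancestor inequality for spanning trees. arXiv:2610.22180.

\bibitem{Friedman} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195 (2008), no.~910.

\bibitem{KLPT} J.~A.~Kelner, J.~R.~Lee, G.~N.~Price and S.-H.~Teng. Metric uniformization and spectral bounds for graphs. \emph{Geom. Funct. Anal.} 21 (2011). arXiv:1008.3594.

\bibitem{KS} B.~Kolbe and J.~Spalding-Jamieson. On eigenvalue bounds for bounded genus graphs and minor-free graphs. arXiv:2608.27179.

\bibitem{KN} M.~Krivelevich and R.~Nenadov. Complete minors in graphs without sparse cuts. \emph{Int. Math. Res. Not.} (2021). arXiv:1812.01961.

\bibitem{Lawler} G.~F.~Lawler. Loop-erased walks intersect infinitely often in four dimensions. \emph{Electron. Commun. Probab.} 3 (1998), 35--42.

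\bibitem{LPS} R.~Lyons, Y.~Peres and O.~Schramm. Markov chain intersections and the loop-erased walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003), 779--791.

\bibitem{PSSS} Y.~Peres, T.~Sauerwald, P.~Sousi and A.~Stauffer. Intersection and mixing times for reversible chains. \emph{Electron. J. Probab.} 22 (2017). arXiv:1412.8458.

\bibitem{Wilson} D.~B.~Wilson. Generating random spanning trees more quickly than the cover time. \emph{Proc. 28th ACM Symposium on the Theory of Computing} (1996), 296--303.

\end{thebibliography}

\end{document}
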